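\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\eps}{\epsilon}
\newcommand{\on}{\operatorname}

\begin{document}

\title[Proper powers and cobordism]{Proper powers, cobordism, and Seifert fibred surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Seifert fibred space over the projective plane which arises by Dehn surgery on a knot has at most two exceptional fibres. This follows from a theorem on presentations: a group with one more relator than generators is non-trivial as soon as three of the relators are proper powers. The proof uses an oriented cobordism from a space of $\on{SU}(2)$-representations to a signed union of projective spaces.
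\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Y$ be a closed 3-manifold obtained by Dehn surgery on a knot in $S^3$, and suppose that $Y$ is Seifert fibred with $m$ exceptional fibres. For homological reasons the base is $S^2$ or $\RP^2$. In the known examples $m\le 4$ in the first case and $m\le 2$ in the second. It is a long-standing question whether these bounds always hold; see Eudave-Mu\~noz \cite{em} and Deruelle-Miyazaki-Motegi \cite{dmm} for examples and background.

There is an algebraic form of this question. The \emph{weight} of a group is the least number of elements whose normal closure is the whole group. A meridian of the knot normally generates $\pi_1(Y)$, so the fundamental group of the base orbifold has weight at most one. Hillman-Howie \cite{hh} studied which 2-orbifold groups have this property, in connection with 2-knots. To our knowledge the case of $\RP^2$ with three or more cone points has remained undecided, and no bound on $m$ was known.

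In this paper we settle both questions for the projective plane.

\begin{theorem}\label{Surgery}\
\begin{enumerate}
\item[(a)] The orbifold group of $\RP^2$ with cone points of orders $p_1,\ldots,p_m\ge2$ has weight one if and only if $m\le 1$, or $m=2$ and $p_1,p_2$ are coprime.
\item[(b)] If surgery on a knot in $S^3$ gives a Seifert fibred space with non-orientable base, then there are at most two exceptional fibres.
\end{enumerate}
\end{theorem}

The bound in (b) is attained \cite{em}. We deduce Theorem \ref{Surgery} from the following statement, which is our main result.

\begin{theorem}\label{Main}
Let $\Gamma$ have a presentation with $n$ generators and at most $n+1$ relators, three of which are proper powers $u_1^{p_1},u_2^{p_2},u_3^{p_3}$, where $p_i\ge2$. Then $\Gamma$ has a non-trivial homomorphism to $\on{SO}(3)$. If $\Gamma$ is perfect, the homomorphism can be chosen so that the image of $u_i$ has order $p_i$ for $p_i$ odd, and order $2$ for $p_i$ even.
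\end{theorem}

The trivial groups $\langle x\mid x^2,x^3\rangle$ and $\langle x,y\mid x^2,x^3,y^2,y^3\rangle$ show that neither numerical hypothesis can be relaxed.

Two special cases are known. For the groups $\langle x,y\mid x^{p},y^{q},w^{s}\rangle$, non-triviality is due to Boyer \cite{bo} and Baumslag-Morgan-Shalen \cite{bms}. For $\langle x,y,z\mid x^p,y^q,z^s,w\rangle$ it is the Scott-Wiegold conjecture, proved by Howie \cite{ho} through a circle-equivariant degree argument in $\on{SU}(2)$. Howie's theorem is the closest predecessor of ours, and the use of conjugacy classes in $\on{SU}(2)$ and of their circle symmetry comes from there. What is new here is that any number of further generators and relators is allowed. A projective plane requires one of each.

Our method is that of Meinrenken-Woodward \cite{mw}. They rescale the holonomies of flat connections on a three-holed sphere until the multiplicative problem becomes a linear one. The moduli space is thereby shown to be cobordant to a union of toric varieties, with signs and indexing supplied by the affine Weyl group. We rescale in the same way, but with the product of the holonomies replaced by an arbitrary system of words. Such a system is not a moment map, and there is no symplectic form to carry along. However, the cobordism and a circle bundle over it survive, and the toric pieces depend only on the exponent sums of the words. A non-zero Chern number then forces the equations to have a solution. The additional generators enter through a local degree, much as in the theorem of Gerstenhaber-Rothaus \cite{gr}.

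We do not obtain a bound for the base $S^2$. That case leads to presentations with two more relators than generators, as does the conjecture that a free product of five non-trivial cyclic groups has weight greater than two (see \cite{ho}). Our argument does not apply to such presentations.

The paper is arranged as follows. Section 2 collects facts on circle actions and puts the relators into a normal form. Section 3 constructs the cobordism. In Section 4 we evaluate its Chern number and derive Theorems \ref{Main} and \ref{Surgery}, together with extensions to links and to ribbon cobordisms. The transversality statement needed in Section 3 is proved in Section 5.

\section{Preliminaries}

\subsection{The circle action}
We identify $G=\on{SU}(2)$ with the unit quaternions and its Lie algebra $\g$ with the imaginary quaternions. Let $S^2\subset\g$ be the unit sphere and $T=\{e^{\bi\alpha}\}$ the maximal torus. The circle $S=T/\{\pm1\}$ acts on $G$, $\g$ and $S^2$ by conjugation. In the splitting $\g=\R\bi\oplus\C\bj$ it fixes the first summand and has weight one on the second. Its fixed sets in $G$ and $S^2$ are $T$ and $\{\pm\bi\}$.

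The action on any product of copies of $G$ and $S^2$ is \emph{semi-free}, that is, free away from the fixed set. For a semi-free action, the normal space at a fixed point has a unique complex structure in which $S$ acts by scalar multiplication. Equivariant linear maps between such spaces are complex linear.

\subsection{Cobordism}
We consider closed oriented manifolds equipped with a principal $S$-bundle, and write $\sim$ for oriented cobordism over which the bundle extends. If $M$ has dimension $2d$ and $c$ is the Chern class of the bundle, then $\int_Mc^d$ is a cobordism invariant. We give $\CP^d$ the Hopf bundle, for which this number is $\pm1$. The following is the simplest instance of the cobordisms of Ginzburg-Guillemin-Karshon \cite{ggk}.

\begin{lemma}\label{Fixed}
Let $Z$ be a compact oriented semi-free $S$-manifold of dimension $2d+2$, whose fixed points are isolated and lie in the interior. For a fixed point $z$, let $\nu(z)=\pm1$ compare the given and the complex orientations of $T_zZ$. Then, with suitable orientation conventions,
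$$\partial Z/S\sim\coprod_{z\in Z^S}\nu(z)\,\CP^d.$$
\end{lemma}

\begin{proof}
Remove a small invariant ball around each fixed point. The action on the remainder is free, and the quotient is the required cobordism.
\end{proof}

\subsection{Normalized words}
Consider the free group on letters $x_1,\ldots,x_k$ and $t_1,\ldots,t_r$, where $r\ge0$.

\begin{definition}
Words $w_0,\ldots,w_r$ are \emph{normalized, with exponents} $f\in\Z^k$, if modulo the commutator subgroup
$$w_0\equiv x_1^{f_1}\cdots x_k^{f_k},\qquad w_j\equiv t_j\quad(1\le j\le r).$$
\end{definition}

\begin{lemma}\label{Normal}
Suppose that the group
\begin{equation}\label{Pres}
\Gamma=\langle x_1,\ldots,x_k,t_1,\ldots,t_r\mid x_1^{p_1},\ldots,x_k^{p_k},w_0,\ldots,w_r\rangle
\end{equation}
is perfect. Then it has a presentation of the same form, with the same elements $x_i$, in which the $w_j$ are normalized. Moreover the $p_i$ are pairwise coprime, and $f_i$ is coprime to $p_i$.
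\end{lemma}

\begin{proof}
Form the $(r+1)\times r$ matrix of exponent sums of the $t_l$ in the $w_j$. The quotient of $\Gamma$ by the $x_i$ is perfect, so the rows of this matrix generate $\Z^r$. Integer row operations therefore reduce it to a zero row followed by the identity matrix. They are realized by permuting, inverting and multiplying the relators $w_j$, which does not change $\Gamma$.

Now $w_0$ is congruent to a word in the $x_i$, and $w_j\equiv t_jy_j$ for $j\ge1$, with $y_j$ a word in the $x_i$. The automorphism of the free group which fixes the $x_i$ and sends $t_j$ to $t_jy_j^{-1}$ normalizes the words.

Finally, $H_1(\Gamma)$ is the quotient of $\bigoplus_i\Z/p_i$ by the element $(f_1,\ldots,f_k)$. Its vanishing gives the last assertion.
\end{proof}

\section{Construction of the cobordism}

\subsection{The space of solutions}
Fix normalized words $w_0,\ldots,w_r$ with exponents $f$, and assume $k\ge2$. Put
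$$X=(S^2)^k\times G^r,\qquad K=G^{r+1}.$$
For $\theta\in\R^k$ define an $S$-equivariant map $\Phi_\theta:X\to K$ by evaluating $(w_0,\ldots,w_r)$ at
$$x_i=\exp(\theta_i\xi_i),\qquad (\xi_1,\ldots,\xi_k,t_1,\ldots,t_r)\in X.$$
Thus $x_i$ runs through the conjugacy class of $e^{\bi\theta_i}$. For $\tau\in(0,\pi)$ let
$$y_\tau=(e^{\bi\tau},1,\ldots,1),\qquad \M(\theta,\tau)=\Phi_\theta^{-1}(y_\tau)/S.$$
For $\eps\in\{\pm1\}^k$ write
$$a_\eps=\sum_i\eps_if_i\theta_i,\qquad n_\eps=\Big\lfloor\frac{a_\eps-\tau}{2\pi}\Big\rfloor+1.$$
We call $\tau$ \emph{generic} if no $a_\eps$ lies in $\tau+2\pi\Z$.

\begin{theorem}\label{Cob}
Suppose that $\tau$ is generic, and that $y_\tau$ is a regular value of $\Phi_\theta$ or is not in its image. Then $S$ acts freely on $\Phi_\theta^{-1}(y_\tau)$, and up to an overall sign
$$\M(\theta,\tau)\sim\coprod_{\eps\in\{\pm1\}^k}\eps_1\cdots\eps_k\,n_\eps\;\CP^{k-2}.$$
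Here a negative multiplicity means that the orientation is reversed.
\end{theorem}

For $r=0$, $k=2$ and $w_0=x_1x_2$, the left side is a moduli space of flat connections on the three-holed sphere. The theorem is then the $\on{SU}(2)$ case of the cobordism to toric varieties in \cite{mw}, without its two-form.

\subsection{Rescaling}
Let $P=X\times[0,1]$, and define
$$F:P\to K,\qquad F(\xi,t,s)=y_\tau^{-1}\,\Phi_{s\theta}(\xi,t).$$
This map is equivariant, because $y_\tau\in T^{r+1}$. We refer to the points of $F^{-1}(1)$ as \emph{solutions}.

\begin{lemma}\label{Abelian}
The fixed solutions are the points
$$\xi_i=\eps_i\bi,\qquad t_j=1,\qquad s\,a_\eps\in\tau+2\pi\Z.$$
If $\tau$ is generic they are finite in number and lie in the interior of $P$. For given $\eps$, their number multiplied by the sign of $a_\eps$ is $n_\eps$. At each of them the restriction $F:P^S\to T^{r+1}$ is a local diffeomorphism, whose Jacobian has the sign of $a_\eps$.
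\end{lemma}

\begin{proof}
The components of $P^S$ are the sets $\{\xi_i=\eps_i\bi\}\times T^r\times[0,1]$. On such a set all letters commute. Since the words are normalized,
$$F=\big(e^{\bi(sa_\eps-\tau)},t_1,\ldots,t_r\big).$$
This describes the fixed solutions, and shows that $a_\eps\ne0$ at each of them. In the coordinates $(s,\arg t_1,\ldots,\arg t_r)$ the Jacobian is $a_\eps$.

There is no fixed solution with $s=0$, since $0<\tau<\pi$, and none with $s=1$, by genericity. The fixed solutions for $\eps$ correspond to the points of $\tau+2\pi\Z$ strictly between $0$ and $a_\eps$. The number of these, with the sign of $a_\eps$, is
$$\Big\lfloor\frac{a_\eps-\tau}{2\pi}\Big\rfloor-\Big\lfloor\frac{-\tau}{2\pi}\Big\rfloor=n_\eps.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{Cob}}
The action on $\Phi_\theta^{-1}(y_\tau)$ is free by Lemma \ref{Abelian}. We modify $F$ three times, each time replacing it by $F\cdot\exp\delta$ for an equivariant map $\delta:P\to\g^{r+1}$. All three maps $\delta$ vanish on $P^S$ and near $s=1$. Hence Lemma \ref{Abelian} remains valid throughout, and the solutions at $s=1$ are unchanged.

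\smallskip
\emph{Step 1: the end $s=0$.} Here all $x_i$ equal $1$, so $F$ factors through a map $F_0:G^r\to K$. The map $F_0$ does not take the value $1$ on the fixed set $T^r$. By Proposition \ref{Transverse} there is an equivariant $\delta_0:G^r\to\g^{r+1}$, vanishing near $T^r$, such that $1$ is a regular value of $F_0\exp\delta_0$. As $\dim G^r<\dim K$, this value is not attained.

Take $\delta=\chi(s)\,\delta_0(t)$, where $\chi$ is a smooth function with $\chi(0)=1$ and $\chi(s)=0$ for $s\ge1/2$. After this modification there are no solutions with $s=0$.

\smallskip
\emph{Step 2: the fixed solutions.} Let $z$ be a fixed solution. The differential of $F$ at $z$ respects the splittings into fixed and normal parts,
$$T_zP=\R^{r+1}\oplus\C^{k+r},\qquad T_1K=\R^{r+1}\oplus\C^{r+1}.$$
It is invertible on the fixed part, by Lemma \ref{Abelian}. On the normal part it is a complex linear map $L$. Choose a complex linear map $L':\C^{k+r}\to\C^{r+1}$ such that $L+L'$ is onto. In an equivariant chart centred at $z$, let $\delta$ be $L'$ applied to the normal coordinates, multiplied by an invariant cutoff function which equals $1$ near $z$.

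We do this in disjoint interior neighbourhoods of the fixed solutions. Afterwards $F$ is a submersion at each of them.

\smallskip
\emph{Step 3: the remaining solutions.} Now $F$ is a submersion at every solution in $P^S\cup\partial P$. By Proposition \ref{Transverse}, a modification supported away from this set makes $1$ a regular value of $F$. It is also a regular value of $F|_{\partial P}$, by Step 1 and the hypothesis of the theorem.

\smallskip
It follows that $Z=F^{-1}(1)$ is a compact semi-free $S$-manifold of dimension
$$(2k+3r+1)-(3r+3)=2k-2,$$
with boundary $\Phi_\theta^{-1}(y_\tau)$. It is oriented by the orientations of $P$ and $K$. Its fixed points are those listed in Lemma \ref{Abelian}, and the tangent space at each of them is $\ker(L+L')\cong\C^{k-1}$.

It remains to find the signs $\nu(z)$. Consider the exact sequence
$$0\to T_zZ\to T_zP\to T_1K\to0.$$
Its normal part is an exact sequence of complex vector spaces, and so is compatible with the complex orientations. Its fixed part contributes the sign of $a_\eps$.

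We must also compare the given orientation of $T_zP$ with the one defined by the splitting in Step 2. The complex orientations of $S^2$ at its two poles induce opposite orientations of the sphere, so the $i$th sphere contributes $\eps_i$, up to a sign independent of $z$. The factor $G^r$ contributes the same sign for every $z$, because $t=1$ at all fixed solutions. The same holds for the target $T_1K$. Therefore, up to an overall sign,
$$\nu(z)=\eps_1\cdots\eps_k\,\on{sign}(a_\eps).$$
The theorem now follows from Lemmas \ref{Fixed} and \ref{Abelian}. \qed

\section{Applications}

\subsection{Equations with prescribed conjugacy classes}
Taking Chern numbers in Theorem \ref{Cob}, and using $\sum_\eps\eps_1\cdots\eps_k=0$, we find
\begin{equation}\label{Chern}
\int_{\M(\theta,\tau)}c^{k-2}=\pm\sum_{\eps}\eps_1\cdots\eps_k\Big\lfloor\frac{a_\eps-\tau}{2\pi}\Big\rfloor.
\end{equation}
The theorem applies in particular when $\M(\theta,\tau)$ is empty. Hence, if $\tau$ is generic and the right side of \eqref{Chern} is non-zero, then $y_\tau$ lies in the image of $\Phi_\theta$. No regularity assumption is needed for this conclusion.

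\begin{proposition}\label{Solve}
Let $k=3$, and let $w_0,\ldots,w_r$ be normalized words with exponents $f$. Given $\theta\in\R^3$, let $\varphi_i\in[0,\pi]$ be the distance from $f_i\theta_i$ to $2\pi\Z$. Suppose that
\begin{equation}\label{Triangle}
|\varphi_1-\varphi_2|<\varphi_3<\varphi_1+\varphi_2,\qquad \varphi_1+\varphi_2+\varphi_3<2\pi.
\end{equation}
Then the equations $w_0=\cdots=w_r=1$ have a solution in $\on{SU}(2)$ with each $x_i$ conjugate to $e^{\bi\theta_i}$.
\end{proposition}

\begin{proof}
By \eqref{Triangle}, none of the numbers $\pm\varphi_1\pm\varphi_2\pm\varphi_3$ lies in $2\pi\Z$. So the same is true of the $a_\eps$. All sufficiently small $\tau>0$ are therefore generic, and for them the sum in \eqref{Chern} equals
$$N=\sum_\eps\eps_1\eps_2\eps_3\Big\lfloor\frac{a_\eps}{2\pi}\Big\rfloor.$$
Regard $N$ as a function of the three numbers $f_i\theta_i$. Adding $2\pi$ to the first changes $N$ by $\sum_\eps\eps_2\eps_3=0$, and reversing its sign replaces $N$ by $-N$. The same holds for the other two. Up to sign, we may thus compute $N$ with $f_i\theta_i$ replaced by $\varphi_i$.

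By \eqref{Triangle}, $a_\eps$ then lies in $(0,2\pi)$ if at most one $\eps_i$ is negative, and in $(-2\pi,0)$ otherwise. The terms of the first kind vanish. The three terms with exactly two negative signs contribute $-1$ each, and the term with three negative signs contributes $+1$. Hence $N=\pm2$.

It follows that $y_\tau\in\Phi_\theta(X)$ for all small $\tau>0$. Since $X$ is compact, $1\in\Phi_\theta(X)$.
\end{proof}

\subsection{Presentations with three proper powers}

\begin{proof}[Proof of Theorem \ref{Main}]
If $\Gamma$ is not perfect, it has a non-trivial finite cyclic quotient, and this embeds in $\on{SO}(3)$. So assume that $\Gamma$ is perfect.

By adding empty relators we may suppose that there are exactly $n+1$. Call the generators $t_1,\ldots,t_n$. Adjoin generators $x_1,x_2,x_3$ and relators $x_i^{-1}u_i$, and replace $u_i^{p_i}$ by $x_i^{p_i}$. This gives a presentation of the form \eqref{Pres}, with $k=3$ and $r=n$. By Lemma \ref{Normal} we may assume that the $w_j$ are normalized, the $p_i$ are pairwise coprime, and $f_i$ is a unit modulo $p_i$.

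Choose integers $m_i$ with
$$f_im_i\equiv\lfloor p_i/2\rfloor\pmod{p_i},$$
and put $\theta_i=\pi m_i/p_i$. Then $\varphi_i$ is $\pi\lfloor p_i/2\rfloor/p_i$ or its supplement. Hence
$$\pi/3\le\varphi_i\le2\pi/3,$$
and both inequalities are strict unless $p_i=3$. At most one of the $p_i$ equals $3$, so \eqref{Triangle} holds.

Proposition \ref{Solve} provides elements of $\on{SU}(2)$ which satisfy all the relations $w_j=1$. They also satisfy $x_i^{p_i}=\pm1$, so they define a homomorphism $\Gamma\to\on{SO}(3)$. The image of $u_i=x_i$ is a rotation through $2\pi m_i/p_i$. Its order is $p_i/\gcd(p_i,\lfloor p_i/2\rfloor)$, which is $p_i$ for $p_i$ odd and $2$ for $p_i$ even.
\end{proof}

\begin{remark}
The only non-trivial finite perfect subgroup of $\on{SO}(3)$ is the icosahedral group. Thus a perfect group as in Theorem \ref{Main} is either infinite or maps onto $A_5$.
\end{remark}

A presentation is called \emph{balanced} if it has as many relators as generators. Let $F_r$ denote the free group of rank $r$.

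\begin{corollary}\label{Weight}
Let $A$ have a balanced presentation in which three relators are proper powers. Then $A*F_r$ has weight at least $r+2$, for every $r\ge0$. In particular this holds when $A$ is a free product of three non-trivial finite cyclic groups.
\end{corollary}

\begin{proof}
Killing $r+1$ elements of $A*F_r$ produces a presentation to which Theorem \ref{Main} applies.
\end{proof}

\subsection{Orbifold groups}
Let $\Sigma$ be a closed connected surface and $b=\dim H_1(\Sigma;\Z/2)$. The orbifold with underlying surface $\Sigma$ and cone points of orders $p_1,\ldots,p_m\ge2$ has fundamental group
$$\Pi=\langle t_1,\ldots,t_b,x_1,\ldots,x_m\mid x_1^{p_1},\ldots,x_m^{p_m},\ R\,x_1\cdots x_m\rangle.$$
Here $R=[t_1,t_2]\cdots[t_{b-1},t_b]$ if $\Sigma$ is orientable, and $R=t_1^2\cdots t_b^2$ otherwise. The group $\Pi$ maps onto $(\Z/2)^b$, so its weight is at least $b$.

\begin{theorem}\label{Orbifold}
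If $m\ge3$, then $\Pi$ has weight at least $b+1$. Equality holds if $m$ is $3$ or $4$ and the $p_i$ are pairwise coprime.
\end{theorem}

\begin{proof}
Killing $x_4,\ldots,x_m$ cannot increase the weight, so for the first assertion we may take $m=3$. The presentation then has $b+3$ generators and $4$ relators. Adding $b$ further relators leaves a non-trivial group, by Theorem \ref{Main}.

For the second assertion, kill $t_1,\ldots,t_b$ and $x_1x_2$. As $p_1$ and $p_2$ are coprime, this kills $x_1$ and $x_2$. What remains is the relation $x_3=1$ if $m=3$, or $x_3x_4=1$ if $m=4$. In both cases the quotient is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Surgery}(a)]
Here $b=1$, and Theorem \ref{Orbifold} excludes $m\ge3$. For $m\le1$ the group is cyclic and non-trivial.

Let $m=2$. If a prime $\ell$ divides $p_1$ and $p_2$, then $H_1(\Pi;\Z/\ell)$ has dimension two, so the weight exceeds one. If $p_1$ and $p_2$ are coprime, killing $t_1$ gives $x_1x_2=1$ and hence the trivial group.
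\end{proof}

\subsection{Dehn surgery}
If $Y$ is obtained by surgery on a link in $S^3$, then $\pi_1(Y)$ is normally generated by the meridians of the components. If $Y$ is also Seifert fibred, $\pi_1(Y)$ maps onto the group $\Pi$ of the base orbifold. Theorem \ref{Orbifold} therefore gives:

\begin{corollary}\label{Links}
Let $Y$ be Seifert fibred over $\Sigma$, with at least three exceptional fibres. Then any link in $S^3$ on which some surgery yields $Y$ has at least $\dim H_1(\Sigma;\Z/2)+1$ components.
\end{corollary}

A non-orientable $\Sigma$ has $H_1(\Sigma;\Z/2)\ne0$, so this proves Theorem \ref{Surgery}(b).

The freedom to add generators and relators also makes the obstruction stable under ribbon cobordism. (The Gerstenhaber-Rothaus theorem was applied to such cobordisms in \cite{dlvw}.)

\begin{corollary}
Let $W$ be a cobordism between closed connected 3-manifolds $Y_0$ and $Y_1$, obtained from $Y_0\times[0,1]$ by attaching $r$ one-handles and $r$ two-handles. Suppose that $Y_1$ is obtained by surgery on a knot in $S^3$. Then $Y_0$ is not Seifert fibred over $\RP^2$ with three or more exceptional fibres. Nor is $Y_0$ a connected sum of three manifolds each having non-zero first homology.
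\end{corollary}

\begin{proof}
Viewed from $Y_1$, the cobordism has only two-handles and three-handles. Hence $\pi_1(W)$ is a quotient of $\pi_1(Y_1)$, and has weight at most one. It is also the quotient of $\pi_1(Y_0)*F_r$ by $r$ relators. So $\pi_1(Y_0)*F_r$ has weight at most $r+1$.

In each of the two excluded cases, $\pi_1(Y_0)$ maps onto a group $A$ as in Corollary \ref{Weight}. In the first case $A$ is the orbifold group of $\RP^2$ with three cone points. In the second it is a free product of three non-trivial finite cyclic groups. Either way we have a contradiction.
\end{proof}

For $r=0$ the statement on connected sums is due to Howie \cite{ho}.

\section{An equivariant transversality principle}

It remains to justify the perturbations in Steps 1 and 3 of the proof of Theorem \ref{Cob}. Equivariant maps cannot always be made transverse, but there is no obstruction on the set where the action is free. We include the standard argument.

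\begin{proposition}\label{Transverse}
Let $P$ be a compact semi-free $S$-manifold, possibly with boundary, and let $F:P\to K=G^{r+1}$ be smooth and equivariant. Put $A=P^S\cup\partial P$, and suppose that $F$ is a submersion at every point of $A\cap F^{-1}(1)$. Then there is a smooth equivariant map $\delta:P\to\g^{r+1}$, vanishing near $A$, such that $1$ is a regular value of $F\exp\delta$.
\end{proposition}

\begin{proof}
Let $B$ be the set of points of $F^{-1}(1)$ at which $F$ is not a submersion. It is compact and disjoint from $A$.

Each $z\in B$ has an invariant neighbourhood $S\times D$, where $D$ is a disc centred at $z$, whose closure is disjoint from $A$. A compactly supported map $D\to\g^{r+1}$ extends uniquely to an equivariant map on $S\times D$, and then by zero to $P$. Its value at $z$ can be prescribed. Since $B$ is compact, we obtain a finite-dimensional space $V$ of equivariant maps, all vanishing near $A$, whose values span $\g^{r+1}$ at every point of $B$.

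Consider
$$\widetilde F:P\times V\to K,\qquad \widetilde F(z,\delta)=F(z)\exp\delta(z).$$
This map is a submersion at every point of $\widetilde F^{-1}(1)$ with $\delta=0$. By compactness of $P$, the same holds for $\delta$ in a neighbourhood $V_0$ of the origin. Hence $\widetilde F^{-1}(1)$ is a manifold over $V_0$, away from $\partial P$. By Sard's theorem its projection to $V_0$ has a regular value $\delta$.

For this $\delta$, the map $F\exp\delta$ is a submersion at all interior points of the preimage of $1$. Near $\partial P$ it agrees with $F$, so it is a submersion at the boundary points of the preimage as well.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bms} G. Baumslag, J. W. Morgan and P. B. Shalen, \emph{Generalized triangle groups}, Math. Proc. Cambridge Philos. Soc. \textbf{102} (1987), 25--31.

\bibitem{bo} S. Boyer, \emph{On proper powers in free products and Dehn surgery}, J. Pure Appl. Algebra \textbf{51} (1988), 217--229.

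\bibitem{dlvw} A. Daemi, T. Lidman, D. S. Vela-Vick and C.-M. M. Wong, \emph{Ribbon homology cobordisms}, Adv. Math. \textbf{408} (2022).

\bibitem{dmm} A. Deruelle, K. Miyazaki and K. Motegi, \emph{Networking Seifert surgeries on knots}, Mem. Amer. Math. Soc. \textbf{217} (2012).

\bibitem{em} M. Eudave-Mu\~noz, \emph{On hyperbolic knots with Seifert fibered Dehn surgeries}, Topology Appl. \textbf{121} (2002), 119--141.

\bibitem{gr} M. Gerstenhaber and O. S. Rothaus, \emph{The solution of sets of equations in groups}, Proc. Nat. Acad. Sci. U.S.A. \textbf{48} (1962), 1531--1533.

\bibitem{ggk} V. Ginzburg, V. Guillemin and Y. Karshon, \emph{Cobordism theory and localization formulas for Hamiltonian group actions}, Internat. Math. Res. Notices (1996), 221--234.

\bibitem{hh} J. A. Hillman and J. Howie, \emph{Seifert fibred knot manifolds}, J. Knot Theory Ramifications \textbf{22} (2013).

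\bibitem{ho} J. Howie, \emph{A proof of the Scott-Wiegold conjecture on free products of cyclic groups}, J. Pure Appl. Algebra \textbf{173} (2002), 167--176.

\bibitem{mw} E. Meinrenken and C. Woodward, \emph{Fusion of Hamiltonian loop group manifolds and cobordism}, arXiv preprint, July 1997.

\end{thebibliography}

\end{document}
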